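\documentclass[a4paper,11pt]{amsart}

\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\ep{\varepsilon}
\def\cala{\mathcal{A}}
\def\call{\mathcal{L}}
\def\calm{\mathcal{M}}
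\def\calo{\mathcal{O}}
\def\calv{\mathcal{V}}

\title[Generators and syzygies of rings of Hilbert modular forms]{Generators and higher syzygies of rings of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a Fuchsian group, J.\ Voight and D.\ Zureick-Brown bound the weights of generators and relations of the ring of modular forms by a constant times the largest order of an elliptic element.

We prove such a bound for all Hilbert modular groups, with a constant which depends neither on the totally real field, nor on its degree, nor on the level. The bound extends to all higher syzygies, and its linear dependence on the elliptic orders is optimal. As a consequence, the Baily--Borel compactification for a torsion-free group has a projectively normal embedding with Koszul coordinate ring in an absolutely bounded weight.
\end{abstract}

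\maketitle

\section{Introduction}\label{sec_intro}

Let $F$ be a totally real number field of degree $n \geq 2$. By a \emph{Hilbert modular group} we mean any subgroup $\Gamma \subset \mathrm{PGL}_2^+(F)$ commensurable with $\mathrm{PSL}_2(\calo_F)$, where $+$ indicates totally positive determinant. It acts on the product $\HH^n$ of $n$ upper half planes. Let $R_m$ be the complex vector space of modular forms of parallel weight $2m$ for $\Gamma$, and call $m$ the \emph{degree} of such a form. The ring
\[
R=R(\Gamma)=\bigoplus_{m \geq 0} R_m
\]
is finitely generated and normal, and $\Proj R$ is the Baily--Borel compactification of $\Gamma \backslash \HH^n$ \cite{BB}. We write $e(\Gamma)$ for the maximum and $q(\Gamma)$ for the least common multiple of the orders of the torsion elements of $\Gamma$. Both are $1$ if $\Gamma$ is torsion-free.

In dimension one, the presentation of the corresponding ring is well understood. After the work of Wagreich, Borisov--Gunnells, Khuri-Makdisi and Rustom (see \cite{Ru}, \cite[Section 1.3]{VZB}), Voight and Zureick-Brown \cite{VZB} prove the following for every Fuchsian group $\Gamma$ of finite covolume:
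\begin{enumerate}
\item $R(\Gamma)$ is generated in degree at most $3e(\Gamma)$.
\item The relations are generated in degree at most $6e(\Gamma)$.
\end{enumerate}
Finding bounds of this kind for Hilbert modular forms is the stated motivation of Landesman, Ruhm and Zhang \cite{LRZ}, who treat section rings on minimal rational surfaces. We consider the problem in its uniform form:

\begin{ques}\label{ques}
Is there an absolute constant $C$ such that $R(\Gamma)$ has generators and relations in degree at most $C e(\Gamma)$ for every Hilbert modular group $\Gamma$?
\end{ques}

General theorems on adjoint bundles give bounds which grow with the dimension. On a smooth projective $n$-fold $X$ with $L$ ample, $K_X+(n+1)L$ is basepoint free \cite{Op}, and $K_X+(n+1+p)L$ satisfies property $(N_p)$ if $L$ is also basepoint free \cite{BL}. For compact locally symmetric varieties, Sung \cite{Su} obtains $(N_p)$ in degree proportional to $(p+1)n$, with a constant depending on the size of embedded polydiscs. Moreover, these results concern smooth varieties, whereas $\Proj R$ is singular at the cusps. We are not aware of a bound in the literature which is uniform in $F$.

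Our main result answers Question \ref{ques} affirmatively, and covers the higher syzygies as well:

\begin{thm}\label{main_thm}
There is an absolute constant $K_0$ with the following property. Let $\Gamma$ be a Hilbert modular group and set $K=\max\{K_0, 2e(\Gamma)+2\}$.
\begin{enumerate}
\item $R$ is generated in degree less than $K$.
\item Let $Q$ be the graded polynomial ring on a minimal set of homogeneous generators of $R$. Then $\Tor^Q_p(R,\C)_m=0$ for any $p \geq 1$ and $m \geq 4(p+1)K$. In particular, the relations are generated in degree less than $8K$.
\end{enumerate}
\end{thm}

We do not compute $K_0$. The dependence on $e(\Gamma)$ in (1) is sharp up to a factor of about two: there are groups with $e(\Gamma)$ arbitrarily large which need a generator of degree at least $e(\Gamma)$ (see the end of Section \ref{sec_proof}). For many fields, this dependence disappears at all levels, including level one:

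\begin{cor}\label{cor_absolute}
Assume that $\Gamma$ is torsion-free, or that $\Q$ is the only subfield of $F$ which is abelian over $\Q$. Then $R$ has generators and relations in weight bounded by an absolute constant.
\end{cor}

Recall that a graded ring generated in degree one satisfies $(N_p)$ if it is defined by quadrics and the first $p$ steps of the resolution of its ideal are linear. It is \emph{Koszul} if its residue field has a linear resolution. For the Veronese subrings $R^{(a)}=\bigoplus_j R_{ja}$, we have the following:

\begin{thm}\label{thm_Np}
Let $a,b \geq \max\{3K_0, 2q(\Gamma)\}$ be multiples of $q(\Gamma)$.
\begin{enumerate}
\item The multiplication $R_a \otimes R_b \rightarrow R_{a+b}$ is surjective. In particular, $R_a$ defines a projectively normal embedding of the Baily--Borel compactification.
\item For any integer $c \geq 23$, the ring $R^{(ca)}$ is Koszul and satisfies $(N_{c+1})$.
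\end{enumerate}
\end{thm}

Both theorems come from a division theorem on $\HH^n$ (Theorem \ref{thm_division}), for which it is enough to divide one peak function at a time, with a small error. Near a given point, only one commutative subgroup of $\Gamma$ is an obstruction. It is unipotent, finite cyclic, or a group of units. The last case is the delicate one, since Lehmer's problem is open and such a group is not known to be uniformly discrete.

Here is the plan of the paper. Section \ref{sec_prelim} collects notation and basic estimates. Section \ref{sec_short} describes the elements of $\Gamma$ with small displacement, and Section \ref{sec_units} contains two lemmas which control groups of units. We prove the division theorem in Section \ref{sec_division} and deduce a vanishing of Koszul homology from it in Section \ref{sec_koszul}. The results above are proved in Section \ref{sec_proof}.

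\section{Preliminaries}\label{sec_prelim}

The letters $C$ and $c$ in estimates denote positive \emph{absolute} constants, which may change from line to line. In particular, they do not depend on $n$. We write $\Nm$ for the norm of $F/\Q$. For standard facts on cusps, Poincar\'e series, Eisenstein series and the Koecher principle, see \cite[Chapter I]{Fr}.

\subsection{Peak functions and Poincar\'e series}
Set $y(z)=\prod_j \im z_j$, and let $\mu$ be the product of the hyperbolic measures on $\HH^n$. For $\gamma \in \mathrm{PSL}_2(\R)^n$, let $J_\gamma$ be its Jacobian determinant. For a function $f$ on $\HH^n$ and $m \in \Z$, put
\[
f|\gamma=f|_m\gamma := (f \circ \gamma) J_\gamma^m, \qquad |f|_m:=|f|\, y^m, \qquad \|f\|_m:=\int_{\HH^n} |f|_m \, d\mu .
\]
Then $|f|\gamma|_m(z)=|f|_m(\gamma z)$. By the Koecher principle, $R_m$ is the space of all holomorphic $f$ with $f|_m\gamma=f$ for $\gamma \in \Gamma$. Let $S_m \subset R_m$ be the space of cusp forms. If $f \in S_m$, then $|f|_m$ is bounded. Let $A_m$ be the Banach space of all holomorphic functions on $\HH^n$ with $\|f\|_m<\infty$.

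The \emph{peak function} at $x \in \HH^n$ and its size are
\[
p_x(z):=y(x)\prod_{j=1}^n \left(\frac{2i}{z_j-\bar{x}_j}\right)^2, \qquad \rho(z,x):=|p_x|_1(z)=\prod_{j=1}^n \cosh^{-2}\frac{d(z_j,x_j)}{2} \leq 1,
\]
where $d$ is the hyperbolic distance. For $m \geq 2$, we set $c_m=((2m-1)/4\pi)^n \leq m^n$ and
\[
\Pi_x f:=c_m \, y(x)^m f(x)\, p_x^m .
\]
Thus $|\Pi_x f|_m(z)=c_m |f|_m(x)\rho(z,x)^m$ and $\Pi_x(f|\gamma)=(\Pi_{\gamma x}f)|\gamma$.

\begin{lem}\label{lem_rho}
Let $x,z,w \in \HH^n$ and $m \geq 2$.
\begin{enumerate}
\item $\int \rho(z,x)^s d\mu(z) \leq (4\pi)^n$ for $s \geq 2$.
\item $\rho(x,w) \geq \rho(x,z)^2\rho(z,w)^2$ and $\rho(x,w) \geq 4^{-n}\rho(x,z)\rho(z,w)$.
\item $\rho(z,x) \leq 4^n y(z)/y(x)$.
\item If $f$ is holomorphic and $|f|_m$ is bounded, then $f=\int \Pi_x f \, d\mu(x)$. This applies to any $f \in A_m$.
\end{enumerate}
\end{lem}

\begin{proof}
In polydisc coordinates centered at $x$, we have $\rho=\prod_j(1-|\zeta_j|^2)$, and the integral in (1) equals $(4\pi/(s-1))^n$. (2) follows from the triangle inequality, together with $\cosh(u+v) \leq 2\cosh u \cosh v$ and
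\[
\cosh(u+v) \leq \sqrt{\cosh 2u \cosh 2v} \leq \cosh^2 u \cosh^2 v .
\]
(3) follows from $|z_j-\bar{x}_j| \geq \im x_j$. The formula in (4), evaluated at $z$, is the mean value property in polydisc coordinates centered at $z$. The same property gives $|f|_m \leq c_m\|f\|_m$ for $f \in A_m$.
\end{proof}

For $m \geq 2$, the Poincar\'e series $P(f)=\sum_{\gamma \in \Gamma} f|\gamma$ defines a bounded linear map $P : A_m \rightarrow S_m$. It is surjective. Indeed, the Petersson product of $h \in S_m$ with $P(p_x^m)$ is $c_m^{-1}y(x)^m h(x)$ by Lemma \ref{lem_rho} (4), so no nonzero cusp form is orthogonal to the image.

\subsection{Cusps}
Let $g \in \mathrm{GL}_2(F)$ represent $\gamma \in \Gamma$. A power of $\gamma$ lies in $\mathrm{PSL}_2(\calo_F)$, so the ratio of the eigenvalues of $g$ is an algebraic unit. Hence
\begin{equation}\label{eq_integral}
\tr^2\gamma:=(\tr g)^2/\det g \in \calo_F .
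\end{equation}
In particular, $\tr g \in \calo_F$ if $\det g=1$.

Let $\kappa \in \mathbb{P}^1(F)$ be a cusp, and conjugate $\Gamma$ so that $\kappa=\infty$. The translations in $\Gamma$ form a lattice $M \subset F$. The stabilizer $\Gamma_\kappa$ consists of maps $z \mapsto uz+\nu$, where $u$ is a totally positive unit. We define the \emph{height} $H_\kappa$ by
\[
H_\kappa(z)^n=y(z)\Big/\min_{0 \neq \nu \in M}|\Nm \nu| .
\]
It is $\Gamma_\kappa$-invariant and independent of the conjugation. Part (2) of the next lemma is Shimizu's lemma.

\begin{lem}\label{lem_height}
Let $\gamma \in \Gamma$ and $z \in \HH^n$.
\begin{enumerate}
\item If $\gamma \neq 1$ is parabolic and fixes $\kappa$, then $\rho(z,\gamma z) \leq (1+\frac14 H_\kappa(z)^{-2})^{-n}$.
\item If $\gamma \notin \Gamma_\kappa$, then $H_\kappa(z)H_\kappa(\gamma z) \leq 1$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume $\kappa=\infty$. (1) We have $\rho(z,z+\nu)^{-1}=\prod_j(1+t_j)$ with $t_j=(\nu_j/2\im z_j)^2$. This is at least $(1+(\prod_j t_j)^{1/n})^n$.

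(2) Let $T$ be the unipotent matrix of a translation $\nu \neq 0$ of minimal norm, and let $g=(g_{ij})$ represent $\gamma$. Then $2-\tr(TgTg^{-1})=g_{21}^2\nu^2/\det g$ is a nonzero element of $\calo_F$. Hence $y(z)y(\gamma z) \leq \Nm(\det g/g_{21}^2) \leq (\Nm \nu)^2$.
\end{proof}

Fix a point $o \in \HH^n$ with trivial stabilizer. By reduction theory, each $f \in R_a$ satisfies $|f|_a =O(1+\sup_\kappa H_\kappa^{an})$. Lemma \ref{lem_rho} (3) gives $H_\kappa(z)^n \leq 4^nH_\kappa(o)^n/\rho(z,o)$, and $\sup_\kappa H_\kappa(o)$ is finite. Thus there is a constant $B_f$ such that
\begin{equation}\label{eq_growth}
|f|_a(z) \leq B_f \, \rho(z,o)^{-a}.
\end{equation}

For $a \geq 2$ and $\kappa=\infty$, let $E_{\kappa,a}=\sum_{\gamma \in \Gamma_\kappa \backslash \Gamma} J_\gamma^a \in R_a$ be the Eisenstein series. Its constant term is $1$ at $\kappa$ and $0$ at the cusps inequivalent to $\kappa$. We need an estimate which does not involve the discriminant or the regulator of $F$.

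\begin{lem}\label{lem_eisenstein}
With $\kappa=\infty$ and $H=H_\kappa$, it holds on $\HH^n$ that
\[
|E_{\kappa,a}-1| \leq 20^n H^{-(2a-2)n}+H^{-2an}.
\]
\end{lem}

\begin{proof}
Let $W=\{H>1\}$ and let $z'$ be a point with $h:=H(z') \leq 1$. The points $w$ given by
\[
w_j=\re z'_j+(u_j+it_j)h^{-1}\im z'_j, \qquad |u_j| \leq 1, \quad 1<t_j \leq 2,
\]
form a subset of $W$ of measure $1$. On this subset, the $j$-th factor of $\rho(z',w)$ equals $4t_jh/(u_j^2+(h+t_j)^2) \geq 4h/5$. Hence $\int_W \rho(z',w)^2 d\mu(w) \geq (4h/5)^{2n}$.

The sets $\gamma^{-1}W$ for $\gamma \in \Gamma_\kappa \backslash \Gamma$ are disjoint by Lemma \ref{lem_height} (2). Taking $z'=\gamma z$ and using Lemma \ref{lem_rho} (1), we obtain
\[
\sum_{\gamma \in \Gamma_\kappa \backslash \Gamma, \ H(\gamma z) \leq 1} H(\gamma z)^{2n} \leq (25\pi/4)^n \leq 20^n .
\]
At most one coset has $H(\gamma z)>1$. The lemma follows, since $|J_\gamma(z)|=(H(\gamma z)/H(z))^n$ and $H(\gamma z) \leq H(z)^{-1}$ for each nontrivial coset.
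\end{proof}

\section{Elements with small displacement}\label{sec_short}

\begin{defn}
A point $x \in \HH^n$ is \emph{deep} if $H_\kappa(x)>8$ for some cusp $\kappa$. Set $\ep=1/5000$. An element $\gamma \in \Gamma$ is \emph{short} at $x$ if $\rho(x,\gamma x) \geq \exp(-\ep n)$.
\end{defn}

In this section, we fix a point $x$ which is not deep. By Lemma \ref{lem_height} (1), any parabolic element $\gamma \neq 1$ of $\Gamma$ satisfies
\begin{equation}\label{eq_parabolic}
\rho(x,\gamma x) \leq (257/256)^{-n}<\exp(-16\ep n).
\end{equation}

The following is a form of the arithmetic Margulis lemma of Breuillard \cite{Br} and Fr\c{a}czyk--Hurtado--Raimbault \cite{FHR}. In our situation it has a direct proof by the trace of a commutator, as in J{\o}rgensen's inequality.

\begin{lem}\label{lem_commute}
If $g,g' \in \mathrm{GL}_2(F)$ represent elements which are short at $x$, then $gg'=g'g$.
\end{lem}

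\begin{proof}
Let $k=gg'g^{-1}g'^{-1} \in \mathrm{SL}_2(F)$. At the $j$-th real place, we use the disc centered at $x_j$ and represent the two elements by matrices
\[
G=\begin{pmatrix} \alpha & \beta \\ \bar\beta & \bar\alpha \end{pmatrix}, \qquad G'=\begin{pmatrix} \alpha' & \beta' \\ \bar\beta' & \bar\alpha' \end{pmatrix}
\]
of determinant one. The $j$-th factor of $\rho(x,gx)$ is $|\alpha|^{-2}$. Hence $u_j:=\log|\alpha\alpha'|^2 \geq 0$ satisfies $\sum_j u_j \leq 2\ep n$. We have $|\beta|^2=|\alpha|^2-1 \leq |\alpha|^2\min\{1,u_j\}$, and similarly for $\beta'$. As the diagonal parts of $G$ and $G'$ commute, the operator norm of $GG'-G'G$ is at most
\[
2(|\alpha\beta'|+|\beta\alpha'|+|\beta\beta'|) \leq 6\sqrt{u_j}\exp(u_j/2).
\]
The $j$-th conjugate of $2-\tr k$ is $\det(GG'-G'G)$. By the inequality of arithmetic and geometric means,
\[
|\Nm(2-\tr k)| \leq \prod_j 36u_j\exp(u_j) \leq (72\ep\exp(2\ep))^n<1.
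\]
Since $\tr k \in \calo_F$, we get $\tr k=2$. Applying Lemma \ref{lem_rho} (2) twice, we also have $\rho(x,kx) \geq \exp(-16\ep n)$. Hence $k=1$ by \eqref{eq_parabolic}.
\end{proof}

We now define a commutative subgroup $\Lambda=\Lambda_x \subset \Gamma$ containing all the elements which are short at $x$. If $1$ is the only such element, we set $\Lambda=\{1\}$. Otherwise, let $g$ represent a nontrivial one. It is semisimple by \eqref{eq_parabolic}, so $L=F[g]$ is an \'etale quadratic $F$-algebra, equal to the centralizer of $g$. We set $\Lambda=\Gamma \cap (L^\times/F^\times)$.

Number the real places so that $L$ splits exactly at the first $r$ of them. At the $j$-th place, the ratio of the two eigenvalues is a homomorphism $\eta_j : \Lambda \rightarrow \C^\times$. It is injective, since $\eta_j(\lambda)=1$ forces $\tr^2\lambda=4$. Its values are algebraic units of degree at most $2n$. They are positive real for $j \leq r$ and of modulus one for $j>r$. There are two cases:
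\begin{itemize}
\item[(a)] $\Lambda=\{1\}$ or $r=0$. Then $\Lambda$ fixes a point of $\HH^n$, so it is finite and hence cyclic. Its order $t$ satisfies $\varphi(t) \leq 2n$, and therefore $t \leq 2\varphi(t)^2 \leq 8n^2$.
\item[(b)] $r \geq 1$. Then $\ell=(\log\eta_j)_{j \leq r}$ embeds $\Lambda$ into $\R^r$. After real M\"obius changes of the first $r$ coordinates, $\lambda \in \Lambda$ acts on them by $z_j \mapsto \eta_j(\lambda)z_j$. Their logarithms give a holomorphic map $\Phi : \HH^n \rightarrow \C^r$ with
\begin{equation}\label{eq_Phi}
0<\im \Phi_j<\pi, \qquad \Phi(\lambda z)=\Phi(z)+\ell(\lambda).
\end{equation}
\end{itemize}

The elements outside $\Lambda$ contribute little to Poincar\'e series:

\begin{lem}\label{lem_tail}
For $\lambda,\lambda' \in \Lambda$ and $10 \leq a \leq b$, it holds that
\[
\sum_{\gamma \in \Gamma \setminus \Lambda} \int \rho(\gamma z,\lambda x)^a\rho(z,\lambda'x)^b \, d\mu(z) \leq C^n\exp(-\ep an/2).
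\]
\end{lem}

\begin{proof}
First we show
\begin{equation}\label{eq_count}
\sum_{\gamma \in \Gamma}\rho(x,\gamma x)^4 \leq C^n .
\end{equation}
Conjugate $\Gamma$ in $\mathrm{PSL}_2(\R)^n$ so that $x=(i,\dots,i)$. Fix, once and for all, a compact symmetric neighborhood $U$ of $1$ in $\mathrm{PSL}_2(\R)$ such that every $u \in U \cdot U$ satisfies $|\tr^2u-4|<1$ and $\cosh^2(d(i,ui)/2) \leq \exp(\ep)$. An element $\gamma \in \Gamma \cap (U \cdot U)^n$ has $\tr^2\gamma=4$ by \eqref{eq_integral} and is short, so $\gamma=1$ by \eqref{eq_parabolic}. Thus the translates $\gamma U^n$ of $U^n=U \times \dots \times U$ are disjoint. For $u \in U^n$, Lemma \ref{lem_rho} (2) gives $\rho(x,\gamma ux)^2 \geq \exp(-4\ep n)\rho(x,\gamma x)^4$. We integrate this over $U^n$ for the Haar measure and sum over $\gamma$. Then \eqref{eq_count} follows from Lemma \ref{lem_rho} (1).

By Lemma \ref{lem_rho} (2), the integrand in the statement is at most
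\[
\rho(z,\lambda'x)^2 \, \rho(x,\lambda^{-1}\gamma\lambda'x)^{(a-2)/2}.
\]
Hence the sum is at most $(4\pi)^n\sum_{\gamma \notin \Lambda}\rho(x,\gamma x)^{(a-2)/2}$. No element outside $\Lambda$ is short, so \eqref{eq_count} bounds this by $C^n\exp(-\ep n(a-10)/2)$.
\end{proof}

\section{Two lemmas on units and lattices}\label{sec_units}

In case (b), we will separate the elements of $\Lambda$ by the functions $\exp(2\pi i\langle \xi,\Phi\rangle)$. Their size is exponential in $|\xi|_1=\sum_j|\xi_j|$, so we need $|\xi|_1=O(n)$ in order to use Lemma \ref{lem_tail}. A loss of even $\log n$ here would make our bounds depend on $n$.

The first lemma is a variant of the estimates of Schur, Erd\H{o}s--Tur\'an and Mignotte \cite{Mi} for the number of real roots.

\begin{lem}\label{lem_real_roots}
Let $\Sigma$ be a Galois-stable set of $N$ algebraic units, of which $\theta N \geq 1$ are positive real numbers. If $\sum_{\alpha \in \Sigma}\bigl|\log|\alpha|\bigr| \leq \theta^2N/400$, then $N \leq C\theta^{-21/10}$.
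\end{lem}

\begin{proof}
Fewer than $\theta N/2$ elements satisfy $|\log|\alpha||>\theta/200$. Hence there are $s=\lceil \theta N/2 \rceil$ elements $\alpha_1,\dots,\alpha_s \in \Sigma$ in a subinterval of $[0,\exp(\delta)]$ of length $\delta:=\theta/80$.

Let $\Delta$ be the Vandermonde determinant with rows $(1,\alpha,\dots,\alpha^{N-1})$ for $\alpha \in \Sigma$. Then $\Delta^2$ is a nonzero integer. For $0 \leq k<s$, replace the row of $\alpha_{k+1}$ by the divided difference at $\alpha_1,\dots,\alpha_{k+1}$. This divides $\Delta$ by $\prod_{i<j \leq s}(\alpha_j-\alpha_i)$, and the new row has entries at most $\exp(\delta N)N^k/k!$. By Hadamard's inequality,
\[
1 \leq |\Delta| \leq N^{N/2}\exp(\theta^2N^2/400)\prod_{k=0}^{s-1}\exp(\delta N)\frac{(\delta N)^k}{k!}.
\]
We have $(\delta N)^k/k! \leq \exp(3\delta N-k)$ and $\theta N/2 \leq s \leq \theta N$. Taking logarithms, we get
\[
\frac{\theta^2N^2}{8}-\frac{N}{2} \leq \frac{s(s-1)}{2} \leq \frac{N}{2}\log N+\frac{21}{400}\theta^2N^2 .
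\]
Thus $\theta^2N \leq 8(1+\log N)$, which implies the lemma.
\end{proof}

\begin{lem}\label{lem_covering}
In case {\rm (b)}, $\ell(\Lambda)$ is a lattice in its real span. The dual lattice in this span has a measurable fundamental domain $\calv$ such that $|\xi|_1 \leq Cn$ for any $\xi \in \calv$.
\end{lem}

\begin{proof}
Set $\theta=r/n$ and $\call=\theta^{-1}\ell(\Lambda) \subset \R^r$. We write $|v|$ for the Euclidean norm.

\begin{claim}\label{clm_lattice}
There are an absolute constant $c_1>0$ and an integer $N \geq 1$ such that
\begin{itemize}
\item[(i)] $r \geq c_1\log(2N)$,
\item[(ii)] at most $N$ points $v \in \call$ satisfy $|v|^2 \leq c_1r$,
\item[(iii)] every nonzero $v \in \call$ satisfies $|v|^2 \geq c_1\log(2N)$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim \ref{clm_lattice}]
For $1 \neq \lambda \in \Lambda$, let $\Sigma(\lambda)=\{\eta_j(\lambda)^{\pm 1} \mid 1 \leq j \leq n\}$. This is the set of all $\alpha$ such that $\alpha+\alpha^{-1}$ is a conjugate of $\tr^2\lambda-2 \neq \pm 2$. Hence it is Galois-stable, and two such sets are equal or disjoint. The proportion of positive real numbers in it is $\theta$, and the mean of $|\log|\alpha||$ on it is $h(\lambda):=|\ell(\lambda)|_1/n$.

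Apply Lemma \ref{lem_real_roots} to finite unions of the sets $\Sigma(\lambda)$ with $h(\lambda) \leq \theta^2/400$. Since $\eta_1$ is injective, there are at most $C\theta^{-21/10}$ such $\lambda$, and for each of them $\eta_1(\lambda)$ has degree at most $C\theta^{-21/10}$.

By Dobrowolski's theorem \cite{Do}, an algebraic unit of degree $D$ which is not a root of unity has logarithmic Mahler measure at least $cD^{-1/20}$. Thus $h(\lambda) \geq cD^{-21/20}$, where $D$ is the degree of $\eta_1(\lambda)$. Using $D \leq 2n$ and the previous paragraph, we find that every $\lambda \neq 1$ satisfies
\begin{equation}\label{eq_h}
h(\lambda) \geq cn^{-21/20} \quad \text{and} \quad h(\lambda) \geq c\,\theta^{9/4}.
\end{equation}
By the Cauchy--Schwarz inequality, $v=\theta^{-1}\ell(\lambda)$ satisfies $|v|^2 \geq r\,(h(\lambda)/\theta^2)^2$.

If $\theta \leq n^{-11/20}$, the first inequality of \eqref{eq_h} gives $|v|^2 \geq cr$ for all $v \neq 0$, and we take $N=1$. If $\theta>n^{-11/20}$, let $N-1$ be the number of $\lambda \neq 1$ with $h(\lambda) \leq \theta^2/400$. Then (ii) holds and $\log(2N) \leq C\log n$. Now (i) follows from $r \geq n^{9/20}$. The second inequality of \eqref{eq_h} gives $|v|^2 \geq cn\theta^{3/2} \geq cn^{7/40}$, which implies (iii).
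\end{proof}

By (ii), $\call$ is discrete. Put $s=\sqrt{c_1r}$. A subset of the ball of radius $(k+1)s$ with mutual distances greater than $s$ has at most $(2k+3)^r$ points. So this ball contains at most $N(2k+3)^r$ points of $\call$. By (i)--(iii), there is an absolute constant $T$ such that
\[
\sum_{0 \neq v \in T\call}\exp(-\pi|v|^2) \leq N(2N)^{-\pi c_1T^2}+\sum_{k \geq 1}N(2k+3)^r\exp(-\pi c_1T^2rk^2) \leq \frac13 .
\]
Let $\calm$ be the dual lattice of $T\call$, of rank $r'$ with $1 \leq r' \leq r$. Write $\vartheta(Y)=\sum_{v \in Y}\exp(-\pi|v|^2)$. For any $u$ in the span of $\calm$, Poisson summation gives
\[
\vartheta(\calm+u) \geq \frac{1-1/3}{1+1/3}\,\vartheta(\calm)=\frac12\,\vartheta(\calm).
\]
On the other hand, by Banaszczyk's inequality \cite[Lemma 1.5]{Ba}, the points of $\calm+u$ of norm greater than $\sqrt{r'}$ contribute at most $2 \cdot 5^{-r'}\vartheta(\calm)<\frac12\vartheta(\calm)$. Hence the covering radius of $\calm$ is at most $\sqrt{r}$.

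The dual lattice of $\ell(\Lambda)$ is $(T/\theta)\calm$. On its Voronoi cell $\calv$, we have $|\xi|_1 \leq \sqrt{r}\,|\xi| \leq Tr/\theta=Tn$.
\end{proof}

\section{Division by modular forms}\label{sec_division}

\begin{defn}
Let $K$ be a positive integer. A nonempty set $\cala$ of integers in $[K/8,K/2-1]$ is \emph{admissible} for $K$ if the order of each torsion element of $\Gamma$ divides some member of $\cala$.
\end{defn}

In this section, $\cala$ is admissible for $K$ and $\{f_i\}$ is a homogeneous basis of $\bigoplus_{a \in \cala}R_a$, with $\deg f_i=a_i$. The constant $K_0$ of Theorem \ref{main_thm} is the one in the next proposition.

\begin{prop}\label{prop_local}
There is an absolute integer $K_0 \geq 80$ such that the following holds if $K \geq K_0$. For any $x \in \HH^n$, there exist $g_i \in A_{K-a_i}$ with
\[
\Bigl\|p_x^K-\sum_i f_ig_i\Bigr\|_K \leq \frac{1}{4K^n}, \qquad \sum_i\|g_i\|_{K-a_i} \leq B,
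\]
where $B$ may depend on $\Gamma$, $K$ and $\{f_i\}$, but not on $x$.
\end{prop}

\begin{proof}
We find $a \in \cala$ and an element of $R_a \cdot A_b$, where $b=K-a>a$, whose distance from $p_x^K$ is at most
\begin{equation}\label{eq_goal}
C^n\exp(-\ep an/4) \leq \bigl(C\exp(-\ep K/32)\bigr)^n .
\end{equation}
The right hand side is at most $1/(4K^n)$ once $K$ exceeds an absolute constant.

\vspace{2mm}
\noindent
{\bf Case} 1: The point $x$ is deep.

Replacing $x$ by a $\Gamma$-translate, we may assume $H_\kappa(x)>8$ for one of finitely many cusps $\kappa$. Move it to $\infty$ and take any $a \in \cala$. By Lemma \ref{lem_rho} (3),
\begin{equation}\label{eq_deep}
H_\kappa(z)^{-n} \leq 2^{-n}\rho(z,x)^{-1}.
\end{equation}
Since $K-2a \geq 2$, Lemmas \ref{lem_eisenstein} and \ref{lem_rho} (1) give
\[
\|p_x^K-E_{\kappa,a}\,p_x^K\|_K=\int|1-E_{\kappa,a}(z)|\,\rho(z,x)^K d\mu(z) \leq 2(80\pi)^n\,2^{-(2a-2)n}.
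\]
Here we regard the factor $p_x^K$ of the product as a function of degree $b$. By \eqref{eq_deep}, $|p_x^K|_b=\rho(\cdot,x)^Ky^{-a}$ is at most a constant, independent of $x$, times $\rho(\cdot,x)^b$. Hence this factor lies in a bounded subset of $A_b$.

\vspace{2mm}
\noindent
{\bf Case} 2: The point $x$ is not deep, and $\Lambda=\Lambda_x$ is cyclic of order $t$.

Take $a \in \cala$ divisible by $t$. We use a zero-sum argument, as in the invariant theory of cyclic groups. Decompose $p_x^{a/t}=\sum_\chi \psi_\chi$ into eigenfunctions for the $t$ characters $\chi$ of $\Lambda$, acting in degree $a/t$. Each $\psi_\chi$ is an average of translates with coefficients of modulus one, so $|\psi_\chi|_{a/t} \leq \max_{\lambda \in \Lambda}\rho(\cdot,\lambda x)^{a/t}$. Expand
\[
p_x^K=\Bigl(\sum_\chi\psi_\chi\Bigr)^{2t-1}p_x^{K-2a+a/t}
\]
into $t^{2t-1}$ terms. By the Erd\H{o}s--Ginzburg--Ziv theorem \cite{EGZ}, among any $2t-1$ characters there are $t$ whose product is trivial. Hence each term is a product $uv$, where $u$ is $\Lambda$-invariant of degree $a$ and
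\[
|u|_a \leq \sum_{\lambda \in \Lambda}\rho(\cdot,\lambda x)^a, \qquad |v|_b \leq \sum_{\lambda \in \Lambda}\rho(\cdot,\lambda x)^b .
\]
We replace $uv$ by $t^{-1}P(u)v \in S_a \cdot A_b$. The difference is $t^{-1}\sum_{\gamma \notin \Lambda}(u|\gamma)v$. By Lemma \ref{lem_tail}, the total error is at most $t^{2t}C^n\exp(-\ep an/2)$.

If $\log t \leq \ep n/8$, then $t^{2t} \leq \exp(\ep an/4)$ since $t \leq a$. Otherwise, $t \leq 8n^2$ shows that $n$ and $t$ are absolutely bounded. Either way we obtain \eqref{eq_goal}.

\vspace{2mm}
\noindent
{\bf Case} 3: The point $x$ is not deep, and $\Lambda=\Lambda_x$ is infinite.

We are in case (b). Take any $a \in \cala$, and let $d\xi$ be the Lebesgue measure of total mass one on the set $\calv$ of Lemma \ref{lem_covering}. For $\xi \in \calv$, put
\[
u_\xi=p_x^a\exp(2\pi i\langle\xi,\Phi\rangle), \qquad v_\xi=p_x^b\exp(-2\pi i\langle\xi,\Phi\rangle).
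\]
By \eqref{eq_Phi}, both exponential factors have modulus at most $\exp(2\pi^2|\xi|_1) \leq C^n$. Since $S_a$ is finite dimensional, the function
\[
\int_\calv P(u_\xi)v_\xi \, d\xi=\sum_{\gamma \in \Gamma}\int_\calv(u_\xi|\gamma)v_\xi \, d\xi
\]
lies in $S_a \cdot A_b$. The term of $\lambda \in \Lambda$ on the right is
\[
(p_x^a|\lambda)\,p_x^b\int_\calv\exp(2\pi i\langle\xi,\ell(\lambda)\rangle)\,d\xi ,
\]
which is $p_x^K$ for $\lambda=1$ and zero otherwise. By Lemma \ref{lem_tail}, the remaining terms have total norm at most $C^n\exp(-\ep an/2)$.

\vspace{2mm}
In Cases 2 and 3, the number of terms and the norms of $u,v,u_\xi,v_\xi$ are bounded independently of $x$. As $P$ is bounded, this gives the constant $B$.
\end{proof}

The approximate statement at each point implies an exact one:

\begin{thm}\label{thm_division}
If $K \geq K_0$, every $\psi \in A_K$ can be written as $\psi=\sum_if_ig_i$ with $g_i \in A_{K-a_i}$.
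\end{thm}

\begin{proof}
The map $x \mapsto p_x^K \in A_K$ is continuous and of constant norm. So $\psi=\int\Pi_x\psi\,d\mu(x)$ converges in $A_K$, and the coefficient of $p_x^K$ has total mass $c_K\|\psi\|_K \leq K^n\|\psi\|_K$. Hence $\psi$ is within $\frac14\|\psi\|_K$ of a finite sum $\sum_ks_kp_{x_k}^K$ with $\sum_k|s_k| \leq K^n\|\psi\|_K$. Applying Proposition \ref{prop_local} to each $x_k$, we obtain $g_i \in A_{K-a_i}$ with
\[
\Bigl\|\psi-\sum_if_ig_i\Bigr\|_K \leq \frac12\|\psi\|_K, \qquad \sum_i\|g_i\|_{K-a_i} \leq BK^n\|\psi\|_K .
\]
We repeat this with the remainder and add up the results. The series converge in $A_{K-a_i}$, hence pointwise, and the remainders tend to zero pointwise.
\end{proof}

\begin{cor}\label{cor_division}
Assume $K \geq K_0$.
\begin{enumerate}
\item $R_K=\sum_{a \in \cala}R_aR_{K-a}$.
\item There are holomorphic functions $g_i$ on $\HH^n$ such that $\sum_if_ig_i=1$ and $|g_i|_{-a_i}\,\rho(\cdot,o)^K$ is bounded.
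\end{enumerate}
\end{cor}

\begin{proof}
(1) We have $S_K=P(A_K)$ and $P(\sum_if_ig_i)=\sum_if_iP(g_i)$. Hence the right hand side contains $S_K$. It also contains the products $E_{\kappa,a}E_{\kappa,K-a}$, which span $R_K/S_K$.

(2) Apply Theorem \ref{thm_division} to $p_o^K$ and divide by this nowhere vanishing function. The bound holds because $|g|_m$ is bounded for $g \in A_m$.
\end{proof}

\section{Vanishing of Koszul homology}\label{sec_koszul}

Let $V$ be a graded subspace of $R_1 \oplus \dots \oplus R_K$. We write $H_p(V;R)$ for the homology of the Koszul complex $(\bigwedge^\bullet V \otimes R,\partial)$, graded by total degree. Corollary \ref{cor_division} (2) gives a contraction of the Koszul complex on $\HH^n$, which is not $\Gamma$-invariant. We patch its translates by a version of the usual \v{C}ech--Koszul argument, with the operators $\Pi_x$ in place of a partition of unity. The patching stops after $p+1$ steps, whatever the dimension is.

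\begin{prop}\label{prop_koszul}
Let $K \geq K_0$, and assume that $V$ contains $\bigoplus_{a \in \cala}R_a$ for a set $\cala$ admissible for $K$. Then $H_p(V;R)_m=0$ for any $p \geq 0$ and $m \geq 4(p+1)K$.
\end{prop}

\begin{proof}
Let $\omega \in \bigwedge^pV \otimes R$ be a cycle of degree $m$. Its coefficients have degree at least $m-pK$.

We first reduce to cusp forms. The constant term at a cusp $\kappa$ is a graded ring homomorphism $R \rightarrow \C[T]$. Let $\omega_\kappa \in \bigwedge^pV \otimes \C[T]$ be the image of $\omega$. For $a \in \cala$, the element $E_{\kappa,a} \in V$ maps to $T^a$, so $\omega_\kappa=\partial(E_{\kappa,a} \wedge T^{-a}\omega_\kappa)$. The coefficients of these primitives have degree at least two. Hence we can lift them simultaneously for a set of representatives of the cusps, using Eisenstein series. Subtracting the boundary of the lift, we may assume that the coefficients of $\omega$ are cusp forms.

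From now on we allow arbitrary holomorphic coefficients, each with its assigned degree. The operators $|\gamma$ and $\Pi_x$ act on the coefficients. We write $|\cdot|$ for the largest of the sizes $|\cdot|_k$ of the coefficients in a fixed basis of $\bigwedge V$. The constants implied by $\ll$ may depend on $\Gamma,V,m$ and $\omega$.

Let $\sigma=\sum_if_i \otimes g_i$ be given by Corollary \ref{cor_division} (2), so that $\partial\sigma=1$. For almost every $x$, there is a unique $\gamma_x \in \Gamma$ maximizing $\rho(\gamma_xx,o)$. Put $\sigma_x=\sigma|\gamma_x$. Then $\partial\sigma_x=1$ and $\sigma_{\gamma x}|\gamma=\sigma_x$ for $\gamma \in \Gamma$. By Lemma \ref{lem_rho} (2) and $\rho(\gamma_xx,o) \geq \rho(x,o)$,
\begin{equation}\label{eq_sigma}
|\sigma_x|(z) \ll \rho(\gamma_xz,o)^{-K} \ll \rho(z,x)^{-K}\rho(x,o)^{-K}.
\end{equation}
For $x_0,\dots,x_p \in \HH^n$, define
\[
\omega_0=\Pi_{x_0}\omega, \qquad \omega_j=\Pi_{x_j}\partial\omega_{j-1} \quad (1 \leq j \leq p).
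\]
Thus $\omega_j$ has exterior degree $p-j$ and depends on $x_0,\dots,x_j$. Since $|\omega|$ is bounded, \eqref{eq_growth} gives inductively
\begin{equation}\label{eq_omega}
|\omega_j|(z) \ll \varpi^{m-pK}\prod_{k=1}^j\rho(x_k,o)^{-K}, \qquad \varpi:=\rho(x_0,x_1)\cdots\rho(x_{j-1},x_j)\rho(x_j,z).
\end{equation}
In particular, $|\partial\omega_j|$ is bounded in $z$ for fixed $x_0,\dots,x_j$. By Lemma \ref{lem_rho} (4),
\begin{equation}\label{eq_integrals}
\int\omega_j\,d\mu(x_j)=\partial\omega_{j-1}, \qquad \int\omega_j\,d\mu(x_k)=0 \quad (k<j),
\end{equation}
where $\partial\omega_{-1}$ stands for $\omega$. For the second equality, note that $\omega_j$ depends on $x_k$ only through the value of $\partial\omega_k$ at $x_{k+1}$, and linearly. The integral of this value vanishes by the first equality, since $\partial^2=0$ and $\partial\omega=0$.

Now integrate over $(x_0,\dots,x_j) \in (\HH^n)^{j+1}$ and set
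\[
\alpha_j=\int\sigma_{x_0} \wedge \dots \wedge \sigma_{x_j} \wedge \omega_j, \qquad \beta_j=\int\sigma_{x_0} \wedge \dots \wedge \sigma_{x_j} \wedge \partial\omega_j, \qquad \beta_{-1}=\omega .
\]
For $z$ in a fixed compact set, both $\rho(x_k,z)$ and $\rho(x_k,o)$ are $\gg \varpi$ by Lemma \ref{lem_rho} (2). By \eqref{eq_sigma} and \eqref{eq_omega}, these integrands, and those with one factor $\sigma_{x_k}$ omitted, are
\[
\ll \varpi^{\,m-2pK-2(p+1)K} \leq \varpi^2 .
\]
So all the integrals converge absolutely and locally uniformly. They are holomorphic, and $\Gamma$-invariant by the equivariance of $\sigma_x$ and $\Pi_x$. Hence $\alpha_j \in \bigwedge^{p+1}V \otimes R$.

By the Leibniz rule and \eqref{eq_integrals}, we have $\partial\alpha_j=(-1)^j(\beta_{j-1}-\beta_j)$. Moreover $\beta_p=0$, since $\omega_p$ has exterior degree zero. Therefore $\omega=\partial\sum_{j=0}^p(-1)^j\alpha_j$.
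\end{proof}

\section{Proof of Theorem \ref{main_thm}}\label{sec_proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
(1) Let $K' \geq K$. The order $t$ of a torsion element is at most $K'/2-1$. If $t<K'/8$, it has a multiple in $[K'/8,K'/4]$. Hence the set of all integers in $[K'/8,K'/2-1]$ is admissible for $K'$. By Corollary \ref{cor_division} (1), $R_{K'}$ is spanned by products of forms of smaller degree.

(2) Take $V=R_1 \oplus \dots \oplus R_K$, and extend the minimal generators to a homogeneous basis of $V$. The added elements lie in the ideal of $R$ generated by the minimal generators. So the Koszul complex of $V$ is isomorphic to that of the minimal generators, tensored with an exterior algebra with zero differential. Thus $\Tor_p^Q(R,\C)$ is a graded direct summand of $H_p(V;R)$, and Proposition \ref{prop_koszul} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_absolute}]
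If $\gamma \in \Gamma$ has order $t$, then $\tr^2\gamma \in F$ generates the abelian field $\Q(\cos(2\pi/t))$. This field is $\Q$ only for $t=1,2,3,4,6$. Hence $e(\Gamma) \leq 6$ under either assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Np}]
(1) Write $q=q(\Gamma)$. We first show that
\begin{equation}\label{eq_mult}
R_aR_b=R_{a+b} \quad \text{for all multiples $a,b$ of $q$ with $a \geq K_0$ and $b \geq a+2$.}
\end{equation}
If $b \leq 7a$, then $\{a\}$ is admissible for $a+b$, and we use Corollary \ref{cor_division} (1). If $b>7a$, there is a multiple $a'$ of $q$ in $[(a+b)/8,(a+b)/4]$. Then $\{a'\}$ is admissible for $a+b$ and $b-a' \geq a+2$. By induction on $b$,
\[
R_{a+b}=R_{a'}R_{a+b-a'}=R_{a'}R_aR_{b-a'} \subset R_aR_b .
\]

Now let $a \leq b$ be as in the theorem. Since $a \geq 2q$, we can write $a=a_1+a_2$ with multiples $a_1,a_2 \geq a/3 \geq K_0$ of $q$. Using \eqref{eq_mult} twice, we get $R_{a+b}=R_{a_1}R_{a_2+b}=R_{a_1}R_{a_2}R_b \subset R_aR_b$. In particular, the normal ring $R^{(a)}$ is generated by $R_a$.

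(2) Give $A=R^{(a)}$ and $S=\Sym R_a$ the standard grading. The set $\{a\}$ is admissible for $3a$, and $A$ is a direct summand of $R$ as an $S$-module. Proposition \ref{prop_koszul} for $V=R_a$ and $K=3a$ shows that
\begin{equation}\label{eq_betti}
\beta_{p,j}:=\dim\Tor_p^S(A,\C)_j=0 \quad \text{for } j \geq 12(p+1).
\end{equation}
Hence $\beta_{p,j}=0$ for $p \geq 1$ and $j>23p$. Bruns, Conca and R\"omer \cite[Section 1, (i) and (ii)]{BCR} prove that, in characteristic zero, $A^{(c)}$ satisfies $(N_{c+1})$ if $\beta_{p,j}=0$ for all $p \geq 1$ and $j>cp$. This gives $(N_{c+1})$ for $c \geq 23$.

By Serre's inequality (see \cite[Proposition 3.3.2]{Av}), the series $\sum_{i,j}\dim\Tor_i^A(\C,\C)_j\,s^it^j$ is bounded coefficientwise by
\[
\frac{(1+st)^{\dim R_a}}{1-\sum_{p \geq 1,\,j}\beta_{p,j}\,s^{p+1}t^j}.
\]
By \eqref{eq_betti}, the top degree $t_i$ of $\Tor_i^A(\C,\C)$ is at most $12i$. Thus $(t_i-1)/(i-1) \leq 23$ for $i \geq 2$. Backelin's theorem \cite{Bac} states that $A^{(c)}$ is Koszul when $c$ is an upper bound for these ratios.
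\end{proof}

Finally, we check that the term $e(\Gamma)$ in Theorem \ref{main_thm} is needed. Let $l \geq 5$ be a prime, $\zeta=\exp(2\pi i/l)$, $F=\Q(\zeta+\zeta^{-1})$ and $\Gamma=\mathrm{PSL}_2(\calo_F)$. If $\Gamma$ has an element of order $t$, then $\cos(\pi/t) \in F$, so $t \in \{1,2,3,l\}$. The element
\[
\gamma=\begin{pmatrix} 0 & -1 \\ 1 & \zeta+\zeta^{-1} \end{pmatrix}
\]
has order $l$, and hence $e(\Gamma)=l$. It fixes the point $z=(-\zeta^{-j})_{1 \leq j \leq (l-1)/2}$, where
\[
J_\gamma(z)=\prod_j\zeta^{-2j}=\zeta^{-(l^2-1)/4}
\]
is a primitive $l$-th root of unity. So every form whose degree is not divisible by $l$ vanishes at $z$. The generators of $R$ have no common zero, and therefore one of them has degree at least $e(\Gamma)$. For large $l$, Theorem \ref{main_thm} gives the upper bound $2e(\Gamma)+1$.

\end{document}
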